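\documentclass{amsart}
\usepackage{amsthm,amssymb}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\hO}{\widehat\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}
\title[Minimal surfaces with round ends]{Minimal surfaces in hyperbolic $3$-space with round ends}
\author{Claude}
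\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Alexandrov embedded minimal surfaces of genus zero in hyperbolic $3$-space whose $n\ge3$ ends are asymptotic to round circles are classified: every plane domain bounded by $n$ circles is the conformal type of exactly one of them. In any genus, only finitely many such surfaces have a given conformal type.
\end{abstract}
\maketitle

\section{Introduction}

Rossman, Umehara and Yamada \cite{RUY} classified the complete surfaces of constant mean curvature $H=1$ in hyperbolic $3$-space $H^3$ with total absolute curvature at most $4\pi$. These have genus zero and at most two ends. For genus zero and an odd number of ends they obtained an inequality, and the irreducible surfaces with three embedded ends are listed in \cite{UY}. Behind these results is a general question:
\begin{quote}
Can the genus zero surfaces of constant mean curvature in $H^3$, with $n$ ends of the simplest kind, be classified for every $n$?
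\end{quote}
Here we answer it for Alexandrov embedded surfaces with $H=0$.

For $H=0$ there is no holomorphic representation like Bryant's. The simplest ends are the {\em round\/} ones, which approach a totally geodesic plane, and hence a round circle at infinity. A surface with round ends has finite $\frac12\int|A|^2\,dA$, where $A$ is the trace-free second fundamental form; for $H=1$ this integral is the total absolute curvature. The surface is {\em Alexandrov embedded\/} if it bounds an immersed $3$-manifold which reaches infinity in one round disc for each end. This includes every embedded surface whose limit circles bound disjoint discs. Precise definitions are in Section~\ref{sec:prelim}. An Alexandrov embedded minimal surface of genus zero with $n$ round ends will be called an {\em $n$-noid}. Our main result, proved in Section~\ref{sec:class}, is a uniformization theorem:

\begin{theorem}\label{thm:main}
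Let $X$ be the complement of $n\ge3$ disjoint closed round discs in the Riemann sphere. Then there is a conformal immersion $f\colon X\to H^3$ which is an $n$-noid, and $f$ is unique up to isometries of $H^3$.
\end{theorem}

By Koebe's theorem every $n$-noid is conformal to such an $X$, so the list is complete. No symmetry or stability is assumed. The limit circles of $f$ are determined by $X$, but they are not its boundary circles, and they are allowed to cross.

\begin{corollary}\label{cor:main}
The $n$-noids with numbered ends, up to orientation-preserving congruence, form a connected manifold of dimension $3n-6$, diffeomorphic to the moduli space of circle domains. For $n=3$ it is $\R^3$. Every conformal or anti-conformal automorphism of an $n$-noid is induced by an isometry of $H^3$.
\end{corollary}

Two of the three parts of the proof do not use the genus, and they give:

\begin{theorem}\label{thm:finite}
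In any genus, only finitely many non-congruent Alexandrov embedded minimal surfaces in $H^3$ with $n\ge3$ round ends have a given conformal type.
\end{theorem}

One circle bounds only a plane. Levitt and Rosenberg \cite{LR} showed that a connected minimal surface which is regular at infinity and bounded by two disjoint circles is a catenoid. We know of no earlier classification with three or more ends. Many examples are known \cite{An1,OS,MW,BHS,JS}, and Alexakis and Mazzeo \cite{AM} developed a degree theory for the map taking a surface to its limit curves. That map is neither injective nor onto even for catenoids, which is why we use the conformal type instead. In $\R^3$, the Alexandrov embedded genus zero surfaces with coplanar ends were classified by Cos\'{\i}n and Ros \cite{CR} for $H=0$, and by Gro{\ss}e-Brauckmann, Kusner and Sullivan \cite{GKS} for $H\neq0$. Mazzeo, Pacard and Pollack \cite{MPP} studied the conformal type as a map on the moduli space for $H\ne0$.

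As in \cite{CR,GKS}, we use the continuity method. In Section~\ref{sec:rigid} we show that a Jacobi field preserving the conformal type is trivial. We work in the bundle of Killing fields, following Hodgson and Kerckhoff \cite{HK}, and extend the deformation inward by a Dirac equation with a chiral boundary condition, as Hijazi and Montiel \cite{HM} do for spinors. (Anderson \cite{An2} introduced conformal class and mean curvature as boundary data for Einstein metrics. Dular and Schlenker \cite{DS} recently gave a Bochner argument for convex boundaries with fixed induced metric.) In Section~\ref{sec:compact} we prove compactness, so that the conformal type defines a finite covering. In Section~\ref{sec:class} we count its sheets over domains with very small holes.

\section{Preliminaries}\label{sec:prelim}

We regard $H^3$ as the hyperboloid in $\R^{3,1}$, and write $r$ for the distance from a point $o$. A plane $\Pi$ with unit normal $N\in\R^{3,1}$ gives coordinates $(x,s)\mapsto x\cosh s+N\sinh s$, with $x\in\Pi$ and $s\in\R$. A {\em graph\/} over $\Pi$ is a surface $s=w(x)$.

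Let $M$ be a closed connected oriented surface with $n\ge3$ points removed. A minimal immersion $f\colon M\to H^3$ has {\em round ends\/} if it maps the $j$-th end diffeomorphically onto the graph of a function $w_j$ over the exterior of a disc in a plane $\Pi_j$, with $|w_j|+|\nabla w_j|\to0$ at infinity. We write $N_j$, $s_j$ for the data of $\Pi_j$, put $V_j=\ip{f,N_j}=\sinh s_j$, and extend $w_j$ arbitrarily over the disc.

We call $f$ {\em Alexandrov embedded\/} if $M=\partial\Omega$ for a connected $3$-manifold $\Omega$, and $f$ extends to an immersion $F\colon\Omega\to H^3$ with the following property, for suitable signs of the $N_j$. Outside a compact set, $\Omega$ is a disjoint union of $n$ pieces, one for each end, and $F$ maps the $j$-th piece diffeomorphically onto a neighborhood of infinity in $\{s_j\le w_j\}$. Then $F$ is proper, and the induced hyperbolic metric on $\Omega$ is complete. We orient $M$ by the outward normal $\nu$. The Jacobi operator is $J=\Delta+|A|^2-2$, and
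\begin{equation}\label{eq:lin}
 \Delta\ip{f,v}=2\ip{f,v}\qquad(v\in\R^{3,1})\;.
\end{equation}

\begin{lemma}\label{lem:decay}
\begin{enumerate}
\item Let $M'\subset M$ be a closed subsurface with compact boundary whose only end is the $j$-th. Then $|V_j|\cosh^2r$ is largest on $\partial M'$. Hence $w_j$ and all its derivatives are $O(e^{-2r})$.
\item A bounded solution of $J\varphi=0$ on an end is $O(e^{-7r/4})$, with all derivatives. This applies to $\ip{k,\nu}$ for a Killing field $k$ preserving $\Pi_j$.
\item If $w_j>0$ near infinity, then $w_j\ge e^{-9r/4}/C$ and $|\nabla w_j|\le Cw_j$ there.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:lin},
\[
 \Delta\cosh^{-\beta}r=\beta\bigl((\beta+1)q-2\bigr)\cosh^{-\beta}r\;,\qquad q=|\nabla\log\cosh r|^2\le1\;,
\]
and $q\to1$ on each end. Use $\beta=2$, $7/4$ and $9/4$ as barriers, together with arbitrarily small multiples of the supersolution $\cosh^{1/2}r$. The derivatives are controlled by interior estimates and Harnack's inequality. Finally, $\ip{k,\nu}$ is bounded because $|k|=O(e^r)$.
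\end{proof}
Note that the proof of (1) only needs $V_j$ to be bounded. The next lemma is a form of Anderson's monotonicity formula \cite{An1}.

\begin{lemma}\label{lem:dens}
Let $M'\subset M$ be a closed subsurface with compact boundary, containing the ends $j\in I$. For all $o\in H^3$ and $t>0$,
\[
 \frac1{\pi\sinh^2t}\int_{M'\cap\{r<t\}}\!\!\cosh r\,dA\le
 \sum_{j\in I}\frac1{\cosh\dist(o,\Pi_j)}+\frac1{2\pi}\int_{\partial M'}\frac{1}{\sinh\max(r,t)}\;.
\]
In particular, the area of $M\cap\{r<t\}$ is at most $n\pi\sinh^2t$.
\end{lemma}
\begin{proof}
The field $\nabla\cosh r/\sinh^2\max(r,t)$ on $M$ has length at most $1/\sinh\max(r,t)$. By \eqref{eq:lin} its divergence is nonnegative, and equals $2\cosh r/\sinh^2t$ for $r<t$. Apply the divergence theorem, cutting each end along a large circle centered at the foot of $o$ in $\Pi_j$.
\end{proof}

\begin{lemma}\label{lem:half}
Each half-space $\Hs_j=\{s_j\le0\}$ lifts to $\Omega$, and near infinity the lift lies in the $j$-th piece. These lifts are disjoint from $M$ and from each other. In particular, $w_j>0$ near infinity.
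\end{lemma}
\begin{proof}
Fix a geodesic normal to $\Pi_j$. Let $\Hs^t\subset\Hs_j$ be the half-space bounded by the plane normal to this geodesic at depth $t$. For $t>0$, all but a compact part of $\Hs^t$ lifts to the $j$-th piece, and for large $t$ all of it does. Decrease $t$. The lift continues up to $t=0$, by completeness, unless it touches $M$. A contact at any $t\ge0$ would make $M$ a plane by the maximum principle, contrary to $n\ge3$. If two lifts met, they would agree on the convex set $\Hs_i\cap\Hs_j$. This set is unbounded if it is not empty, while the pieces are disjoint.
\end{proof}

We now describe the surfaces near $f$. Choose $R_0$ so that $M\cap\{r\ge R_0\}$ consists of the $n$ graphs, each meeting every sphere $r=R\ge R_0$ transversally in one circle. Then
\begin{equation}\label{eq:outer}
 \Omega\cap\{r\ge R_0\}\ \text{ is the disjoint union of the regions }\ \{s_j\le w_j,\ r\ge R_0\}\;.
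\end{equation}
Indeed, the proper function $r\circ F$ has no critical points there, on $\Omega$ or on $M$, so this set has $n$ components. On the $j$-th component, the number of $F$-preimages is locally constant off the $j$-th graph, and it is known near infinity.

Let $\chi_j$ be a function of $r$ on the $j$-th region which rises from $0$ to $1$ on $[R_0+1,R_0+2]$, extended by zero to $\Omega$. Let $p_j$ range over the $3$-dimensional space of Killing fields normal along $\Pi_j$, and let $\varphi\in C^{2,1/2}(M)$, with the uniform H\"older norm. For small $(p,\varphi)$ set
\[
 f_{p,\varphi}(x)=\exp\Bigl(\sum\chi_j(x)p_j\Bigr)\cdot\exp_{f(x)}\bigl(\varphi(x)\nu(x)\bigr)\;.
\]
Surfaces {\em converge\/} to $f$ if, up to congruence and reparametrization, they have this form with $(p,\varphi)\to0$.

\begin{lemma}\label{lem:open}
If $f_{p,\varphi}$ is minimal and $|p|+\|\varphi\|_{C^1}$ is small, then $f_{p,\varphi}$ has round ends and is Alexandrov embedded. The required smallness depends only on $R_0$, on $\max|A|$, and on the width of an embedded normal collar of $M$ in $\Omega$.
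\end{lemma}
\begin{proof}
The $j$-th end is a bounded graph over $\exp(p_j)\Pi_j$, so it is round by the proof of Lemma~\ref{lem:decay}~(1). To extend $f_{p,\varphi}$, first move $F$ along the normal geodesics of the collar by $\varphi$ times a cut-off function of the depth, and then apply $\exp(\sum\chi_jp_j)$.
\end{proof}

The mean curvature of $f_{p,\varphi}$ defines a smooth map $\mathbf H$ into $C^{0,1/2}(M)$. Up to a constant factor, its derivative at $0$ is
\[
 (p,\varphi)\longmapsto J\Bigl(\varphi+\sum\chi_j\ip{p_j,\nu}\Bigr)\;.
\]
Since $\Delta-2$ is invertible and $|A|^2$ decays, $d\mathbf H$ is Fredholm of index $3n$. Its kernel $\mathcal J$ contains the normal parts of Killing fields. These form a $6$-dimensional space $\mathcal K$, because $M$ has no continuous group of conformal automorphisms.

Each end is quasiconformal to an end of the hyperbolic plane, so $M$ is the interior of a compact bordered Riemann surface. The Beltrami coefficient of $f_{p,\varphi}$ depends smoothly on $(p,\varphi)$ in $L^\infty$. By the Ahlfors--Bers theory \cite{Ah}, it defines a smooth map $\tau$ into the Teichm\"uller space of bordered surfaces. This is a real submanifold of the Teichm\"uller space of the double, and in genus zero it has dimension $3n-6$.

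\section{Infinitesimal rigidity}\label{sec:rigid}

In this section and the next, $f$ is an Alexandrov embedded minimal surface of any genus with $n\ge3$ round ends.

\begin{theorem}\label{thm:rigid}
The kernel of $d\tau$ on $\mathcal J$ is $\mathcal K$.
\end{theorem}

The proof needs some notation, a lemma and an integral formula. On an oriented hyperbolic $3$-manifold, let $E$ be the complexified tangent bundle. Extend $\ip{\,,}$ and $\times$ bilinearly, and set
\[
 D_Xa=\nabla_Xa+iX\times a\;.
\]
This connection is flat. Its parallel sections are the fields $\omega+iW$, where $W$ is Killing and $\nabla_XW=\omega\times X$. Thus $E$ is the bundle of local Killing fields \cite{HK}. For an $E$-valued $1$-form $\alpha$ and a positive orthonormal frame, put
\[
 \alpha_k=\alpha(e_k)\;,\qquad\tr\alpha=\sum\ip{\alpha_k,e_k}\;,\qquad\rot\alpha=\sum e_k\times\alpha_k\;.
\]
Then $\tr Da=\Div a$ and $\rot Da=\curl a-2ia$. Along a surface we take $e_3=\nu$ and put
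\[
 \kappa(\alpha)=e_1\times\alpha_2-e_2\times\alpha_1=\sum_{k=1,2}\bigl(\ip{\alpha_k,e_k}\nu-\ip{\alpha_k,\nu}e_k\bigr)\;.
\]
Both $\kappa(\alpha)$ and $\ip{\rot\alpha,\nu}$ involve only $\alpha_1$ and $\alpha_2$.

If $\alpha$ is $D$-closed, then $d^\nabla\alpha(X,Y)=-i\bigl(X\times\alpha(Y)-Y\times\alpha(X)\bigr)$. Hence $\ip{d^\nabla\alpha\wedge\bar\alpha}$ is $i\bigl(\sum\ip{\alpha_k,e_l}\ip{\bar\alpha_l,e_k}-|\tr\alpha|^2\bigr)$ times the volume form $dV$, and we obtain
\begin{equation}\label{eq:bulk}
 d\ip{\alpha\wedge\bar\alpha}=2i\bigl(|\alpha|^2-|\rot\alpha|^2-|\tr\alpha|^2\bigr)\,dV\;,\qquad
 \Div\rot\alpha=-2i\tr\alpha\;.
\end{equation}
(For the second formula, write $\alpha=Da$ locally.) In the same way, for any section $c$ along a surface,
\begin{equation}\label{eq:surf}
 d\ip{c,\bar\alpha}=\ip{Dc\wedge\bar\alpha}+2i\ip{c,\kappa(\bar\alpha)}\,dA\;.
\end{equation}

\begin{lemma}\label{lem:bdry}
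Let $W$ be a variation field of a minimal surface which, to first order, preserves the mean curvature and changes the metric $g$ by $2ug$. Define $\omega$ by $\nabla_XW=uX+\omega\times X$ for tangent $X$. Then $\alpha=D(\omega+iW)$ satisfies
\begin{equation}\label{eq:bdry}
 \Im\alpha(X)=uX\;,\qquad\kappa(\alpha)=2iu\nu-\nu\times\nabla u\;,\qquad\ip{\rot\alpha,\nu}=0\;.
\end{equation}
\end{lemma}
\begin{proof}
The first equation is the definition of $\omega$, and it gives $\Im\kappa(\alpha)=2u\nu$. The imaginary part of $d^\nabla\alpha(e_1,e_2)=-i\kappa(\alpha)$ is $\nu\times\nabla u=-\Re\kappa(\alpha)$. For the last equation, let $BX=\nabla_X\nu$. The variation of $\nu$ is $\omega\times\nu$, so varying this relation gives
\[
 \nabla_X(\omega\times\nu)+\ip{W,\nu}X=\nabla_{BX}W+\dot BX\;.
\]
Since $\Re\alpha(X)=\nabla_X\omega-X\times W$, this says $\Re\alpha(X)\times\nu=(\dot B+uB)X$. Now take the trace.
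\end{proof}

Remove from $\Omega$ the interiors of the half-spaces of Lemma~\ref{lem:half}, and double the rest along the $n$ planes. We get a complete oriented hyperbolic manifold $\hO$, bounded by $M$ and its mirror image. Outside a compact set, $\hO$ consists of $n$ thin slabs $|s_j|\le w_j$. We call a pair $b=(c_0,c)$, consisting of a complex function and a section of $E$ on $\hO$, {\em admissible\/} if it is smooth, has compact support, and satisfies
\begin{equation}\label{eq:bc}
 c=c^T+ic_0\nu\;,\qquad i\nu\times c^T=c^T\qquad\text{on }\partial\hO\;,
\end{equation}
where $c^T$ is the tangential part.

\begin{proposition}\label{prop:formula}
Let $\alpha^0$ be a smooth $D$-closed form and $h^0$ a smooth function on $\hO$, with $\alpha^0,h^0,\nabla h^0\in L^2$. Suppose that on $\partial\hO$ the form $\alpha^0$ satisfies \eqref{eq:bdry} for a real function $u$, and $h^0=-u$. For admissible $b$, put $\alpha=\alpha^0+Dc$ and $h=h^0+c_0$. Then
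\begin{multline}\label{eq:formula}
 \int_{\hO}\bigl(|\tr\alpha|^2+|\rot\alpha+\nabla h|^2\bigr)\\
 =\int_{\hO}\bigl(|\alpha|^2+|\nabla h|^2+4\Re(i\bar h\tr\alpha)\bigr)+\int_{\partial\hO}\bigl(|c^T|^2+4|c_0|^2\bigr)\;.
\end{multline}
\end{proposition}
\begin{proof}
Apply Stokes' theorem to \eqref{eq:bulk}. Cut-off functions with bounded gradient show that there is no term at infinity. We obtain \eqref{eq:formula} with the boundary integrand
\begin{equation}\label{eq:integrand}
 2\Re(\bar hm)-\Im\ip{\alpha_1,\bar\alpha_2}\;,\qquad m=\ip{\rot\alpha,\nu}\;.
\end{equation}
By \eqref{eq:bdry}, $\Im\ip{\alpha^0_1,\bar\alpha^0_2}=-u\ip{\rot\alpha^0,\nu}=0$, so this integrand has compact support. By \eqref{eq:surf},
\begin{equation}\label{eq:split}
 -\int\Im\ip{\alpha_1,\bar\alpha_2}=2\Re\int\ip{c,\overline{\kappa(\alpha^0)}}+\int\ip{c,\overline{\kappa(Dc)}}\;.
\end{equation}
Here and below, integrals, gradients and divergences are taken on $\partial\hO$. From \eqref{eq:bc} and $\tr B=0$ we get
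\[
 m=i\Div c^T+2c_0\;,\qquad\kappa(Dc)=(\Div c^T)\nu-i\nabla c_0+Bc^T+c^T\;.
\]
Also $\ip{c^T,B\bar c^T}=0$, since $c^T$ is isotropic and $B$ is trace-free. Integration by parts now gives
\begin{align*}
 \int\ip{c,\overline{\kappa(\alpha^0)}}&=\int\bigl(2uc_0-i\ip{c^T,\nabla u}\bigr)=\int um\;,\\
 \int\ip{c,\overline{\kappa(Dc)}}&=\int\bigl(|c^T|^2-2\Re(i\bar c_0\Div c^T)\bigr)
 =\int\bigl(|c^T|^2+4|c_0|^2-2\Re(\bar c_0m)\bigr)\;.
\end{align*}
Since $h=c_0-u$, the terms containing $m$ in \eqref{eq:integrand} and \eqref{eq:split} cancel.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Clearly $d\tau$ vanishes on $\mathcal K$. Let $(p,\varphi)\in\mathcal J$ with $d\tau(p,\varphi)=0$. By Proposition~\ref{prop:A} in Appendix~\ref{app:A}, this Jacobi field is the normal part of a field $W$ as in Lemma~\ref{lem:bdry}, and there are $\alpha^0$, $h^0$ as in Proposition~\ref{prop:formula} with $\alpha^0=D(\omega+iW)$ on $TM$.

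\subsection*{Step 1}
Consider the operator
\[
 Lb=(-\Div c,\ \curl c-2ic+\nabla c_0)\;.
\]
With $\alpha^0=0$ and $h^0=0$, formula \eqref{eq:formula} gives, in $L^2$ norms,
\[
 \|Dc\|^2+\|\nabla c_0\|^2+\|b\|^2_{\partial\hO}\le\|Lb\|^2+4\|b\|\,\|Lb\|\;.
\]
The left side controls $\|b\|^2$. On the compact part this is the Poincar\'e inequality, and on the slabs it follows by integrating along vertical segments. Hence
\begin{equation}\label{eq:coer}
 \|b\|+\|Dc\|+\|\nabla c_0\|+\|b\|_{\partial\hO}\le C\|Lb\|
\end{equation}
for all admissible $b$.

\subsection*{Step 2}
We show that the $Lb$ are dense in $L^2$. Regard $b=c_0+c$ as a complex quaternion. Then $L$ has principal part $\sum e_k\nabla_k$, and \eqref{eq:bc} reads $i\nu b=b$. This is a chirality condition for a Dirac operator, so it is elliptic, and weak solutions are smooth up to the boundary \cite{BB}. For the bilinear pairing,
\[
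 \int_{\hO}\bigl(\ip{Lb,b'}-\ip{b,Lb'}\bigr)=\int_{\partial\hO}\bigl(c_0\ip{c',\nu}-\ip{c,\nu}c_0'+\ip{\nu\times c,c'}\bigr)\;,
\]
and the rank $2$ subspace \eqref{eq:bc} is its own annihilator for the form on the right. So if $b'\in L^2$ annihilates all $Lb$, then $b'$ is smooth, satisfies \eqref{eq:bc}, and $Lb'=0$. Applying \eqref{eq:coer} to cut-offs of $b'$, we find $b'=0$.

\subsection*{Step 3}
Choose admissible $b_k$ with $Lb_k\to(\tr\alpha^0,-\rot\alpha^0-\nabla h^0)$. By \eqref{eq:coer} they converge to a pair $(c_0,c)$. The left side of \eqref{eq:formula} tends to zero, and so does the term $\bar h\tr\alpha$. Therefore $\alpha^0=-Dc$ in $\hO$, and $c=0$ on $\partial\hO$. Thus $c$ is smooth and $\alpha^0$ vanishes on $TM$. So $\omega+iW$ is parallel, and $W$ is the restriction of a Killing field.
\end{proof}

\begin{remark*}
If the boundary has constant mean curvature $H$, with balls counted as positive, the same computation gives the boundary integrand
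\[
 (H+1)|c^T|^2+2(H+2)|c_0|^2+4Hu\Re c_0-2Hu^2\;.
\]
This is nonnegative exactly for $-1\le H\le0$. So the method does not apply to the mean convex side of a surface with $H=1$, and we make no claim about that case.
\end{remark*}

\section{Compactness}\label{sec:compact}

\begin{theorem}\label{thm:compact}
Let $f_k$ be Alexandrov embedded minimal surfaces with $n\ge3$ round ends, whose conformal types converge in the moduli space of bordered Riemann surfaces. Then a subsequence converges to a surface of the same kind.
\end{theorem}

We begin with a curvature estimate. Let $\iota(x)$ be the smaller of $1$ and the injectivity radius of $M$ at $x$. Since the Gaussian curvature is at most $-1$, the function $\iota$ is $1$-Lipschitz.

\begin{lemma}\label{lem:curv}
There is a constant $C$, depending only on $n$, such that $\iota|A|\le C$.
\end{lemma}
\begin{proof}
Otherwise, take a sequence with $\max\iota|A|\to\infty$, and rescale so that $|A|=1$ at the maximum point. A subsequence converges to a complete, simply connected, non-flat minimal surface in $\R^3$. It has quadratic area growth by Lemma~\ref{lem:dens}, hence finite total curvature by the Gauss--Bonnet formula. Its single end is then an $m$-sheeted graph with slope tending to zero, and $m\ge2$ because the total curvature is $2\pi(m-1)$ \cite{Os,JM}.

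Intersect this end with a large round cylinder about the limit normal. It follows that some surface of the sequence contains a null-homotopic Jordan curve $\Gamma$ with the following properties. The curve $f(\Gamma)$ lies on the boundary of a solid tube $T$ about a geodesic, winds $m$ times around it, and is transverse to the Killing field $Y$ of translations along it.

By Meeks and Yau \cite{MY}, a null-homotopic Jordan curve in the boundary of a compact mean convex $3$-manifold, with corners allowed, bounds an embedded disc of least area. Apply this in the $F$-preimage of a large ball. We get a stable minimal disc $S$, immersed in $H^3$, with boundary $f(\Gamma)$. (If $S\subset M$, stability follows from the inward variations alone.) The distance from the geodesic is convex. So the interior of $S$ lies in the interior of $T$, and by Hopf's lemma $S$ is transverse to $\partial T$ along its boundary. Hence the normal part of $Y$ has no zero on $\partial S$. It is a Jacobi field, so by stability it has no zero on $S$.

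The projection of $S$ to the disc of $Y$-orbits in $T$ is therefore a covering map. Its degree is $m\ge2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compact}]
All constants are independent of $k$, which we omit.

\subsection*{Step 1}
The compact bordered surface carries a conformal metric $g_0$ of bounded area in which essential loops have length at least $1/C$. Suppose $M$ has an essential loop of induced length $\ell<1$, and take $o$ on its image. For a regular value $t\in(\ell,1)$ of $r$, consider the component of $\{r\le t\}$ containing the loop. Its boundary curves are essential, since a disc bounded by one of them would lie in $\{r\le t\}$ by the maximum principle, and would then contain the loop. The coarea formula, the conformal invariance of energy and Lemma~\ref{lem:dens} give
\[
 \log\frac1\ell\le C\int_{\ell<r<1}|d\log r|_{g_0}\,dA_{g_0}
 \le C\Bigl(\int_{\ell<r<1}\frac{dA}{r^2}\Bigr)^{1/2}\le C\Bigl(1+\log\frac1\ell\Bigr)^{1/2}.
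\]
So $\ell$ is bounded below, and $|A|\le C$ by Lemma~\ref{lem:curv}.

\subsection*{Step 2}
By the Ahlfors--Schwarz lemma, the induced metric is at most the Poincar\'e metric of $M$. So the convex core of the Poincar\'e metric has bounded induced diameter and boundary length. Move a point of the core to a fixed point $o$, and let $M_j$ be the complementary annulus at the $j$-th end.

Apply Lemma~\ref{lem:dens} to $M_j$, with $t\to0$, at a point $q\in f(M_j)$ at a large fixed distance $R$ from $o$. We get $1\le1/\cosh\dist(q,\Pi_j)+Ce^{-R}$, so $\dist(o,\Pi_j)\le C$. Lemma~\ref{lem:decay} now gives $|V_j|\le Ce^{-2r}$ on $M_j$. Since $|A|\le C$, the slope of $M_j$ over $\Pi_j$ is uniformly small for large $r$. Thus $M_j$ covers the exterior of a disc of fixed size in $\Pi_j$. This covering has one sheet near infinity, so it is a graph.

The rest of $M$ is connected, lies in a fixed ball, and has bounded area and curvature. So it has bounded diameter, and a subsequence converges smoothly there. The planes converge too, and the graphs decay uniformly. Hence the $f_k$ converge to a minimal surface $f$ with round ends.

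\subsection*{Step 3}
By Step~2, $R_0$ can be chosen uniformly. In view of Lemma~\ref{lem:open}, applied to $f_k$, it remains to find collars of uniform width. Suppose there are none. Since $|A|\le C$, there are then geodesic chords of $\Omega$ which start normally to $M$ and whose lengths tend to zero. The sheet of $M$ at the far end of such a chord is locally a normal graph over the first sheet. The graph function is positive and satisfies a linear elliptic equation with bounded coefficients. By Harnack's inequality, the normal chords remain of length $o(1)$ along every path of bounded length in $M$. Take a path to a point with $r=R_0+2$. There the normal chord has length at least $1$ by \eqref{eq:outer}, provided $R_0$ is large. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
The derivative of $(\mathbf H,\tau)$ is Fredholm, with kernel $\mathcal K$ by Theorem~\ref{thm:rigid}. So each surface is isolated, up to congruence, among those with the same $\tau$. The mapping class group acts properly discontinuously, so it is also isolated among those with the same conformal type. Now apply Theorem~\ref{thm:compact}.
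\end{proof}

\section{Classification of $n$-noids}\label{sec:class}

Let $\mathcal M_n$ be the space of $n$-noids with numbered ends, up to orientation-preserving congruence. Let $\mathcal C_n$ be the space of circle domains with $n$ numbered boundary circles, up to M\"obius transformations. It is a connected manifold of dimension $3n-6$, covered by Teichm\"uller space.

By Theorem~\ref{thm:rigid}, $\dim\mathcal J\le6+(3n-6)$, which is the index of $d\mathbf H$. So $d\mathbf H$ is onto, and $\mathbf H^{-1}(0)$ is a $3n$-manifold near $0$. On it $\tau$ is a submersion whose fibers are locally the congruence classes. With Theorem~\ref{thm:compact}, this shows that
\begin{equation}\label{eq:cover}
 \text{the conformal type }\ \mathcal M_n\to\mathcal C_n\ \text{ is a finite smooth covering.}
\end{equation}
It has at least one sheet, by Proposition~\ref{prop:B} in Appendix~\ref{app:B}.

To count the sheets, number the ends $0,\dots,m$, where $m=n-1$. Fix distinct points $z^*_1=0$, $z^*_2>0$, $z_3^*,\dots,z^*_m$ of the unit disc $\D$. Let $\mathcal P$ be the $(3n-6)$-cell of pairs $(z,b)$ where $b\in[\frac12,2]^m$, and $z$ lies in a small closed ball about $z^*$ with $z_1=0$ and $z_2>0$. For small $\eps$ we embed $\mathcal P$ in $\mathcal C_n$ by
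\[
 X_\eps(z,b)=\D\setminus\bigcup_{j=1}^m\{\zeta:|\zeta-z_j|\le\delta_j\}\;,\qquad\delta_j=\frac{\eps^2b_j^2(1-|z_j|^2)}{16}\;.
\]
The unit circle is the end $0$. We keep $\Pi_0$ and $N_0$ fixed, and identify the oriented plane $\Pi_0\subset N_0^\perp=\R^{2,1}$ with $\D$.

Since $M$ has negative curvature and expanding ends, the $j$-th hole is surrounded by a unique closed geodesic $\gamma_j$. These geodesics are simple and disjoint. They cut $M$ into a central piece $M_0$ and annuli $M_1,\dots,M_m$. Let $\eta$ be the conormal of $\gamma_j$ pointing into $M_j$, let $\mathbf x=f-V_0N_0$, and set
\[
 \Phi_j=\int_{\gamma_j}(\mathbf x\,\partial_\eta V_0-V_0\,\partial_\eta\mathbf x)\in\R^{2,1}\;.
\]
Thus $\ip{\Phi_j,e}$ is the flux of the Killing field $N_0\wedge e$. By \eqref{eq:lin}, it depends only on the homology class of $\gamma_j$.

\begin{proposition}\label{prop:neck}
Consider a sequence of $n$-noids of types $X_\eps(z,b)$, with $\eps\to0$ and $(z,b)$ convergent in $\mathcal P$. After congruences, and along a subsequence, the following hold.
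\begin{enumerate}
\item The planes $\Pi_j$ tend to $\Pi_0$, and $f(\gamma_j)$ shrinks to $\lim z_j$. Away from $f(\partial M_i)$, each $M_i$ is a graph over $\Pi_i$ tending uniformly to zero with its derivatives.
\item Magnified by $1/\eps$ about suitable points $o_j$, the surfaces near $\gamma_j$ tend to a catenoid centered at the origin, with waist radius $\lim b_j$ and axis normal to $\Pi_0$. Its upper half comes from $M_j$.
\item At distances between $R\eps$ and $1/R$ from $o_j$, the pieces $M_0$ and $M_j$ are graphs over $\Pi_0$. The upper limit of their slopes tends to zero as $R\to\infty$.
\item $\Phi_j=2\pi\eps\hat b_j\hat z_j$, where $\hat z_j\in\Pi_0$ and $(\hat z_j,\hat b_j)-(z_j,b_j)\to0$. The projection of $o_j$ to $\Pi_0$ is within $o(\eps)$ of $\hat z_j$.
\end{enumerate}
\end{proposition}
\begin{proof}
The length $2\pi a_j$ of $\gamma_j$ is at most the Poincar\'e length of its class, so $a_j\to0$. Consider points of $M_i$ whose distance from $f(\gamma_j)$ is $\gg a_j$ for each $\gamma_j\subset\partial M_i$. At such points, Lemma~\ref{lem:dens} bounds the area ratios of $M_i$, at all radii, by $1+o(1)$. It also shows that these points approach $\Pi_i$. By Allard's theorem \cite{Al}, $M_i$ converges smoothly and with multiplicity one near them, on the scale of their distance from $f(\partial M_i)$, or on unit scale if that is smaller.

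\subsection*{Step 1}
Since $M_i$ is connected, all of it approaches $\Pi_i$. Let $x_j\in\Pi_0$ be the projection of a point of $f(\gamma_j)$, and arrange that $x_1=0$. Outside discs about the $x_j$, with radii tending to zero slowly enough, $M_0$ is a graph of slope $o(1)$. The inverse of the projection is an injective $(1+o(1))$-quasiconformal map $\psi$ into $X_\eps(z,b)$.

Extend $\psi$ by reflection in the unit circle. These maps omit $0$ and $\infty$, and their domains exhaust the sphere minus a finite set. They send small circles about $0$ to curves winding once about $0$. So they subconverge to a rotation, which we may take to be the identity. A small circle about $\lim x_j$ is sent to a curve enclosing the $j$-th hole, so $\lim x_j=\lim z_j$.

The same argument applies to $M_j$. In the coordinate $\delta_j/(\zeta-z_j)$, the immersion tends to an isometry of $\D$ onto $\lim\Pi_j$ which takes $0$ to $\lim z_j$.

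\subsection*{Step 2}
By Step~1, a neighborhood of $\gamma_j$ of fixed width lies in an annulus, whose essential loops have length at least $2\pi a_j$. Magnify by $1/a_j$. By Lemma~\ref{lem:curv}, we get in the limit a complete minimal annulus in $\R^3$ with a closed geodesic of length $2\pi$. Its density at infinity is at most $2$, by Lemma~\ref{lem:dens} for $M_0$ and $M_j$. So its total curvature is at most $4\pi$, and it is a catenoid of waist radius $1$ \cite{Os}. Let $o_j$ correspond to its center, and let $r$ be the distance from $o_j$.

\subsection*{Step 3}
On any scale between $a_j$ and $1$, each of $M_0$ and $M_j$ tends to a single plane through the origin, since the area ratios tend to $1$. We must show that this plane does not drift with the scale. Write $\zeta=z_j+e^{t+i\theta}$. An injective holomorphic map $\C^*\to\C^*$ of degree one is linear. So on the part of $M_0$ where $Ra_j\le r\le1/R$, the map $G=f-o_j$ is close, near each circle $t=\text{const}$, to a conformal linear function of $e^{t+i\theta}$. The relative $C^1$ error is arbitrarily small for large $R$ and late terms of the sequence. This linear function is approximately $\Re(v(t)e^{t+i\theta})$, where
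\[
 v(t)=\frac{e^{-t}}{2\pi}\int_0^{2\pi}(G+G_t)e^{-i\theta}\,d\theta\;.
\]
By \eqref{eq:lin}, $G_{tt}+G_{\theta\theta}=O(r^2)$, and so $|v'|\le Cr|v|$. As $r$ grows exponentially in $t$, we have $\int r\,dt\le C/R$. Hence the tangent plane and the ratio $r/e^t$ are nearly constant across the whole region. The same holds on $M_j$, with $-t$ in place of $t$.

Compare the two edges of each region. The tangent planes show that the axis is normal to $\Pi_0$ and that $\Pi_j\to\Pi_0$. If the waist is at $t=t_j$, the ratios give
\[
 \frac{a_j}2e^{-t_j}\sim\frac2{1-|z_j|^2}\;,\qquad\frac{a_j}2e^{t_j}\sim2\delta_j\;.
\]
Multiplying, we get $a_j\sim\eps b_j$. This proves (1), (3) and the first part of (2). Evaluating $\Phi_j$ on the waist, we find
\begin{equation}\label{eq:sign}
 \Phi_j=\pm2\pi\eps b_j\bigl(z_j+o(1)\bigr)\;,
\end{equation}
with the plus sign exactly when $M_j$ gives the upper half.

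\subsection*{Step 4}
Fix small discs about the $z_j$, and let $w$ be the graph function of $M_0$ outside them. Consider the points $x$ for which $w(x)>0$ and the vertical segment from the lift of $\Hs_0$ at $x$ first meets $M$ at the graph point. These include all $x$ near infinity, and form an open set. This set is also closed. Indeed, a limit segment has positive length by Lemma~\ref{lem:half}. It could meet $M$ earlier only tangentially, and by (1) all sheets of $M$ near it are almost horizontal. Hence $w>0$.

By Harnack's inequality and Lemma~\ref{lem:decay}, for a fixed point $x_0$ the functions $w/w(x_0)$ subconverge to a positive decaying solution of $\Delta h=2h$ on the punctured plane $\Pi_0$. By B\^ocher's theorem, $h$ is a sum of Green's functions with singularities $-A_j\log\dist(\cdot,z_j)$, where the $A_j\ge0$ are not all zero. Then $\Phi_j/w(x_0)\to2\pi A_jz_j$. By \eqref{eq:sign}, all $A_j$ are positive, all signs are plus, and $w(x_0)$ is comparable to $\eps$.

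Finally, write $o_j=x\cosh s+N_0\sinh s$, so that $s\to0$, and let $e\in T_x\Pi_0$ be a unit vector. The Killing field $(N_0\cosh s+x\sinh s)\wedge e$ is a rotation about a horizontal axis through $o_j$. By (2), its flux across $\gamma_j$ is $o(\eps^2)$. The flux of $x\wedge e$, computed over a fixed circle, is even in $w$ and vanishes for $w=0$, so it is $O(\eps^2)$. Hence $\ip{\Phi_j,e}=o(\eps^2)$, which completes (4).
\end{proof}

\begin{proposition}\label{prop:unique}
Suppose two sequences $f$, $f'$ satisfy the conclusions of Proposition~\ref{prop:neck} with the same $\eps$, and $\Phi_j=\Phi'_j=2\pi\eps z_j^*$ for all $j$. Then eventually the two surfaces coincide.
\end{proposition}
\begin{proof}
Suppose not. Fix a large $R$. At distance at least $R\eps$ from the necks, we compare corresponding pieces as graphs over $\Pi_0$. The difference of the graph functions solves a linear elliptic equation. By Proposition~\ref{prop:neck}, on the scale $\lambda$ about $z_j^*$ this equation tends to
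\begin{itemize}
\item[(a)] the linearized minimal graph equation on a catenoid end, which has no term of order zero, if $\lambda\asymp\eps$,
\item[(b)] Laplace's equation on $\R^2\setminus\{0\}$, if $\eps\ll\lambda\ll1$,
\item[(c)] $\Delta v=2v$ on the punctured plane $\Pi_0$, if $\lambda\asymp1$.
\end{itemize}
In case (b), Fourier expansion shows that a solution bounded by $|x|^{3/2}$, or by $|x|^{-3/2}$, is zero.

\subsection*{Step 1}
Let $v$ be the difference for $M_0$ and $M_0'$, and let $\rho$ be the smaller of $1$ and the distance to $\{z_1^*,\dots,z_m^*\}$. We claim that
\begin{equation}\label{eq:A}
 |v|\le C(\eps/\rho)^{3/2}\max_{\rho=R\eps}|v|\;.
\end{equation}
Since $v$ decays at infinity, the maximum principle shows that $\rho^{3/2}|v|$ is largest at a point at some distance $\lambda\le1$ from the $z_j^*$. If \eqref{eq:A} fails, rescale by $\lambda$ and normalize $v$ at that point. We get a nonzero limit. In case (a) it vanishes on the inner circle and at infinity, which is impossible. Case (b) is excluded above. In case (c) it is bounded at infinity and $O(\rho^{-3/2})$ at each $z_j^*$, so it has at worst a logarithmic term and a dipole there. But $\Phi_j=\Phi_j'$ gives $\int(\mathbf x\,\partial_\eta v-v\,\partial_\eta\mathbf x)=0$ around $z_j^*$ in the limit. These three equations remove both singular terms. So the limit is a bounded solution on $\Pi_0$, hence zero. This proves \eqref{eq:A}.

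By (2) and (4) of Proposition~\ref{prop:neck}, $v$ oscillates by $o(\eps)$ on each annulus $R\eps\le\rho\le R'\eps$. For large $R'$, \eqref{eq:A} then gives $\max_{\rho=R\eps}|v|=o(\eps)$. So the magnified necks of $f$ and $f'$ tend to the same catenoids in the same coordinates, and there $f'$ is the normal graph over $f$ of a function $\varphi=o(\eps)$. Let $\mu$ be the maximum of $|\varphi|$ over all the necks, within distance $3R\eps$ of their axes. By analyticity, $\mu>0$.

\subsection*{Step 2}
Now let $v$ be the difference for $M_j$ and $M'_j$, and let $\rho=\dist(\cdot,z_j^*)$. We claim that
\begin{equation}\label{eq:B}
 |v|\le C(\rho/\eps)^{3/2}\mu\qquad(R\eps\le\rho\le2)\;.
\end{equation}
Let $T$ be an isometry nearest to the identity with $T\Pi_j'=\Pi_j$, and let $|T|$ be its distance from the identity. Put $S=|T|+\max\rho^{-3/2}|v|$, and suppose that $S\gg\eps^{-3/2}\mu$.

As graphs over $\Pi_j$, the surfaces $TM_j'$ and $M_j$ differ by $O(S)$ near $\rho=1$, and hence everywhere beyond, by the maximum principle. So $v/S$ subconverges on $\Pi_0\setminus\{z_j^*\}$ to a solution $h_0+h_1$ of (c), where $h_0$ is bounded and $h_1$ is a linear function on $\R^{2,1}$ of size comparable to $\lim|T|/S$. The sum is $O(\rho^{3/2})$ at $z_j^*$. Thus $h_0$ is regular, hence zero. Then $h_1$ vanishes with its gradient at $z_j^*$, so it is zero too.

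Therefore $|T|=o(S)$, and $\rho^{-3/2}|v|$ is largest on a scale $\lambda\to0$. Rescaling gives a nonzero limit of type (a) or (b). Type (b) is excluded. A limit of type (a) vanishes on the annulus $R\eps\le\rho\le2R\eps$, and so everywhere by analyticity. This proves \eqref{eq:B}.

\subsection*{Step 3}
By \eqref{eq:A} and \eqref{eq:B}, on at least one of the catenoids $\varphi/\mu$ subconverges to a nonzero Jacobi field. In the usual conformal coordinates it satisfies
\[
 \varphi_{tt}+\varphi_{\theta\theta}+\frac{2\varphi}{\cosh^2t}=0\;,\qquad|\varphi|\le Ce^{3t/2}\quad(t\in\R)\;.
\]
The solutions in the Fourier mode $l\ge0$ are spanned by
\begin{alignat*}{2}
 &\tanh t\;,\quad t\tanh t-1&\qquad&(l=0)\;,\\
 &1/\cosh t\;,\quad\sinh t+t/\cosh t&&(l=1)\;,\\
 &(l\mp\tanh t)e^{\pm lt}&&(l\ge2)\;.
\end{alignat*}
No nonzero combination satisfies the bound at both $t=-\infty$ and $t=+\infty$. This is a contradiction.
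\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}]
Suppose the covering \eqref{eq:cover} has at least two sheets. Over the cell $X_\eps(\mathcal P)$ it then has two disjoint continuous sections. For small $\eps$, normalize each of their surfaces by $\hat z_1=0$ and $\hat z_2>0$. Each section gives a continuous map $(z,b)\mapsto(\hat z,\hat b)$ on $\mathcal P$. By Proposition~\ref{prop:neck}, these maps tend uniformly to the identity as $\eps\to0$. By Brouwer's theorem, both take the value $(z^*,(1,\dots,1))$. This gives two distinct $n$-noids with $\Phi_j=2\pi\eps z_j^*$ for every small $\eps$, contradicting Proposition~\ref{prop:unique}.

So $\mathcal M_n\to\mathcal C_n$ is a diffeomorphism. A conformal automorphism which preserves each of the $n\ge3$ boundary circles is the identity, and the orientation of an $n$-noid can be reversed by composing with a reflection of $H^3$. Theorem~\ref{thm:main} follows. The space $\mathcal C_3$ is parametrized by the three boundary lengths of the Poincar\'e convex core. Finally, if $\sigma$ is a conformal or anti-conformal automorphism, apply the uniqueness to $f$ and $f\circ\sigma$.
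\end{proof}

\appendix
\section{}\label{app:A}

Here we construct the extension used in the proof of Theorem~\ref{thm:rigid}.

\begin{proposition}\label{prop:A}
Let $(p,\varphi)\in\mathcal J$ and $d\tau(p,\varphi)=0$. Then there is a vector field $\xi$ on $M$ such that $W=\sum\chi_jp_j+\varphi\nu+df(\xi)$ satisfies the assumptions of Lemma~\ref{lem:bdry}. Moreover, there are $\alpha^0$ and $h^0$ as in Proposition~\ref{prop:formula} such that $\alpha^0=Da$ on $TM$, where $a=\omega+iW$.
\end{proposition}
\begin{proof}
On the $j$-th end, use the Poincar\'e disc coordinate $\zeta$ of $\Pi_j$, and put $y=1-|\zeta|\asymp e^{-r}$. The induced metric is $\cosh^2w_j\,g_{\Pi_j}+dw_j^2$. By Lemma~\ref{lem:decay}, its Beltrami coefficient is $O(y^4)$. The variation of this coefficient comes from $\varphi A$, and is $O(y^{15/4})$. Each derivative in $\zeta$ costs one power of $y$. So both are of class $C^{3,1/2}$ on the double of $M$, formed by reflection in the circles $|\zeta|=1$.

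Since $d\tau(p,\varphi)=0$, the variation of the complex structure is cancelled by a vector field $\xi$ on the double, which we may take to be symmetric. By Schauder theory $\xi$ is $C^3$, and its equation gives $\partial\xi/\partial\bar\zeta=O(y^3)$. So the $2$-jet of $\xi$ at a boundary point $\zeta_0$ is holomorphic and symmetric. It is therefore the $2$-jet of a Killing field $k$ preserving $\Pi_j$, and $k$ stays bounded as $\zeta_0$ varies. On the hyperbolic unit ball about $(1-y)\zeta_0$, Taylor's formula gives $\xi-k=O(y^2)$ in the hyperbolic $C^2$ norm. On the graph over this ball,
\[
 W-p_j-k=\varphi\nu+df(\xi-k)+dw_j(k)\,\partial_s=O(y^{7/4})\quad\text{in }C^2\;,
\]
by Lemma~\ref{lem:decay}~(2). Regarding Killing fields as parallel sections of $E$, we conclude that
\begin{equation}\label{eq:asym}
 a-p_j-k=O(y^{7/4})\quad\text{and}\quad u=O(y^{7/4})\qquad\text{in }C^1\;.
\end{equation}

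The reflection $\sigma$ of $\hO$ acts on $E$, preserving $D$ and the norm, and it fixes $k$. On the $j$-th slab, define $a_j$ to be $a-p_j$ on the top, $\sigma(a-p_j)$ on the bottom, and affine with respect to $D$ along vertical segments. Then $a_j$ is $\sigma$-invariant. By \eqref{eq:asym} and Lemma~\ref{lem:decay}~(3), $|Da_j|=|D(a_j-k)|\le Cy^{7/4}/w_j$. Hence
\[
 \int|Da_j|^2\,dV\le C\int_0^1y^{7/2}\,y^{-9/4}\,\frac{dy}{y^2}<\infty\;.
\]
Using a partition of unity, choose a smooth section $\tilde a$ on the half of $\hO$ containing $M$ with three properties. It equals $a$ on $M$. It equals $p_j+a_j$ far out in the $j$-th slab. Near $\Pi_j$, the difference $\tilde a-p_j$ extends to a smooth $\sigma$-invariant section. Then $D\tilde a$ and its mirror image form a smooth closed form $\alpha^0\in L^2$. Lemma~\ref{lem:bdry}, applied to $W$ and to its mirror image, gives \eqref{eq:bdry} on both boundary components. For $h^0$, take any smooth extension of $-u$ which is independent of $s_j$ far out in the slabs.
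\end{proof}

\section{}\label{app:B}

The continuity method needs one example for each $n$. We use catenoids as barriers, as in \cite{OS,HW}.

\begin{proposition}\label{prop:B}
For every $n\ge3$ there is an embedded $n$-noid.
\end{proposition}
\begin{proof}
Two disjoint circles bound a catenoid if their planes are close enough \cite{Go}. Choose half-spaces $\Hs_1,\dots,\Hs_n$ with disjoint closed ideal discs, so that the $j$-th and $(j+1)$-th circles bound a catenoid for each $j<n$. Remove from the ball $\{r\le R\}$ the open sides of these catenoids which contain the axes $L_j$. After moving the catenoids slightly to make them transverse, what remains is mean convex with corners. It is irreducible because its complement is connected.

For large $R$, its boundary contains the planar domain
\[
 P=\{r=R,\ s_j\ge e^{-R}\text{ for all }j\}\;.
\]
An essential simple closed curve in $P$ links some $L_j$, so $P$ is incompressible. In a compact irreducible mean convex $3$-manifold, an incompressible surface is isotopic, with its boundary fixed, to an embedded surface of least area \cite[\S6]{HS}. So we get a stable embedded minimal planar domain $\Sigma_R$ with boundary $\partial P$.

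By the convex hull property, outside a fixed ball $\Sigma_R$ splits into $n$ parts, one near each circle. On the $j$-th part, the barrier of Lemma~\ref{lem:decay} gives $|V_j|\le Ce^{-2r}+\sinh e^{-R}$. Stable surfaces have bounded curvature away from their boundary \cite{Sc}. So for a fixed $R_1$, the $j$-th part consists of $m_j\ge1$ graphs in the range $R_1\le r\le R-2$. The proof of Lemma~\ref{lem:dens}, applied to $\Sigma_R$, bounds the left side of that lemma by $\sum_j1/\cosh\dist(o,\Pi_j)+o(1)$. Hence a subsequence converges as $R\to\infty$. In the limit, each graph over $\Pi_j$ contributes $1/\cosh\dist(o,\Pi_j)$ to that left side as $t\to\infty$. Thus every $m_j$ is $1$.

The limit is an embedded minimal surface of genus zero with $n$ round ends. It misses the axes, so a component containing the $j$-th end also contains the $(j+1)$-th. Hence it is connected. The complement of the ideal discs is connected, so all the discs lie on the same side of the surface, and we take that side as $\Omega$.
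\end{proof}

\begin{thebibliography}{MPP}
\bibitem[Ah]{Ah} L.~V.~Ahlfors, {\sc Lectures on Quasiconformal Mappings}, 2nd ed., Amer. Math. Soc., 2006.
\bibitem[AM]{AM} S.~Alexakis and R.~Mazzeo, {\itshape Renormalized area and properly embedded minimal surfaces in hyperbolic $3$-manifolds}, Comm. Math. Phys. {\bfseries 297} (2010), 621--651.
\bibitem[Al]{Al} W.~K.~Allard, {\itshape On the first variation of a varifold}, Ann. of Math. {\bfseries 95} (1972), 417--491.
\bibitem[An1]{An1} M.~T.~Anderson, {\itshape Complete minimal varieties in hyperbolic space}, Invent. Math. {\bfseries 69} (1982), 477--494.
\bibitem[An2]{An2} \bysame, {\itshape On boundary value problems for Einstein metrics}, Geom. Topol. {\bfseries 12} (2008), 2009--2045.
\bibitem[BB]{BB} C.~B\"ar and W.~Ballmann, {\itshape Boundary value problems for elliptic differential operators of first order}, Surv. Differ. Geom. {\bfseries 17} (2012), 1--78.
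\bibitem[BHS]{BHS} A.~I.~Bobenko, S.~Heller and N.~Schmitt, {\itshape Minimal $n$-noids in hyperbolic and anti-de Sitter $3$-space}, arXiv:1902.07992.
\bibitem[CR]{CR} C.~Cos\'{\i}n and A.~Ros, {\itshape A Plateau problem at infinity for properly immersed minimal surfaces with finite total curvature}, Indiana Univ. Math. J. {\bfseries 50} (2001), 847--879.
\bibitem[DS]{DS} B.~Dular and J.-M.~Schlenker, {\itshape Convex co-compact hyperbolic manifolds are determined by the induced metric on the boundary of their convex core}, arXiv:2612.00396.
\bibitem[Go]{Go} J.~M.~Gomes, {\itshape Spherical surfaces with constant mean curvature in hyperbolic space}, Bol. Soc. Brasil. Mat. {\bfseries 18} (1987), 49--73.
\bibitem[GKS]{GKS} K.~Gro{\ss}e-Brauckmann, R.~Kusner and J.~M.~Sullivan, {\itshape Coplanar constant mean curvature surfaces}, Comm. Anal. Geom. {\bfseries 15} (2007), 985--1023.
\bibitem[HS]{HS} J.~Hass and P.~Scott, {\itshape The existence of least area surfaces in $3$-manifolds}, Trans. Amer. Math. Soc. {\bfseries 310} (1988), 87--114.
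\bibitem[HM]{HM} O.~Hijazi and S.~Montiel, {\itshape A holographic principle for the existence of parallel spinor fields and an inequality of Shi--Tam type}, Asian J. Math. {\bfseries 18} (2014), 489--506.
\bibitem[HK]{HK} C.~D.~Hodgson and S.~P.~Kerckhoff, {\itshape Rigidity of hyperbolic cone-manifolds and hyperbolic Dehn surgery}, J. Differential Geom. {\bfseries 48} (1998), 1--59.
\bibitem[HW]{HW} Z.~Huang and B.~Wang, {\itshape Counting minimal surfaces in quasi-Fuchsian three-manifolds}, arXiv:1204.4944.
\bibitem[JS]{JS} A.~Jim\'enez Grande and G.~Smith, {\itshape On embedded minimal surfaces of Costa--Hoffman--Meeks type in hyperbolic space}, arXiv:1805.12194.
\bibitem[JM]{JM} L.~P.~Jorge and W.~H.~Meeks III, {\itshape The topology of complete minimal surfaces of finite total Gaussian curvature}, Topology {\bfseries 22} (1983), 203--221.
\bibitem[LR]{LR} G.~Levitt and H.~Rosenberg, {\itshape Symmetry of constant mean curvature hypersurfaces in hyperbolic space}, Duke Math. J. {\bfseries 52} (1985), 53--59.
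\bibitem[MW]{MW} F.~Mart\'{\i}n and B.~White, {\itshape Properly embedded, area-minimizing surfaces in hyperbolic $3$-space}, J. Differential Geom. {\bfseries 97} (2014), 515--544.
\bibitem[MPP]{MPP} R.~Mazzeo, F.~Pacard and D.~Pollack, {\itshape The conformal theory of Alexandrov embedded constant mean curvature surfaces in $\R^3$}, arXiv:math/0110099.
\bibitem[MY]{MY} W.~H.~Meeks III and S.-T.~Yau, {\itshape The existence of embedded minimal surfaces and the problem of uniqueness}, Math. Z. {\bfseries 179} (1982), 151--168.
\bibitem[OS]{OS} G.~de Oliveira and M.~Soret, {\itshape Complete minimal surfaces in hyperbolic space}, Math. Ann. {\bfseries 311} (1998), 397--419.
\bibitem[Os]{Os} R.~Osserman, {\sc A Survey of Minimal Surfaces}, 2nd ed., Dover, 1986.
\bibitem[RUY]{RUY} W.~Rossman, M.~Umehara and K.~Yamada, {\itshape Mean curvature $1$ surfaces in hyperbolic $3$-space with low total curvature II}, arXiv:math/0102035.
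\bibitem[Sc]{Sc} R.~Schoen, {\itshape Estimates for stable minimal surfaces in three-dimensional manifolds}, Ann. of Math. Stud. {\bfseries 103} (1983), 111--126.
\bibitem[UY]{UY} M.~Umehara and K.~Yamada, {\itshape Metrics of constant curvature $1$ with three conical singularities on the $2$-sphere}, Illinois J. Math. {\bfseries 44} (2000), 72--94.
\end{thebibliography}
\end{document}
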